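\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}

\begin{document}
\title[Weak limits of vortex filaments]{Weak limits of vortex filaments\\ and the selfsimilar dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the limits of closed solutions of the binormal flow when the initial curves converge only uniformly and their lengths stay bounded, so that a fixed fraction of the length may be hidden in oscillations. The limit is again a solution of the binormal flow, run at a speed $\nu$ that is constant in space and in time. The limiting initial curve can be any locally injective rectifiable curve, and at a corner we recover the selfsimilar dynamics. Kelvin waves of slope $\delta$ give $\nu=1-\delta^2+O(\delta^3)$, and every speed in $(0,1]$ occurs for every initial curve. The proof rests on a bound for the Floquet solutions, obtained from Green potentials on the spectral curve, that involves only the length and the discriminant.
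\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $\chi(t,\cdot)$ be a curve in $\R^3$ parametrized by arclength $x$, with unit tangent $T=\chi_x$. The binormal flow
\begin{equation}\label{BF}
\chi_t=\chi_x\wedge\chi_{xx}
\end{equation}
is the model of Da Rios \cite{DaR} for a thin vortex in an ideal fluid. It is completely integrable \cite{Ha,FT}, and smooth closed curves have global smooth evolutions \cite{SSB}. Its selfsimilar solutions are $\sqrt t\,\Theta(x/\sqrt t)$, with
\begin{equation}\label{profile}
\tfrac12\Theta-\tfrac s2\Theta'=\Theta'\wedge\Theta'',\qquad |\Theta'|=1.
\end{equation}
Guti\'errez, Rivas and Vega \cite{GRV} showed that for unit vectors $A^+\neq-A^-$ exactly one of them starts from the corner $xA^\pm$, $\pm x\geq0$.

Banica and Vega proved in \cite{BV13} that the formation of this corner survives small regular perturbations of the filament function. They later treated the initial value problem with one corner \cite{BV15} and polygonal lines \cite{BV20}; see \cite{BLTV} for lower regularity. Closed polygons were studied algebraically and numerically by de la Hoz and Vega \cite{HV14,HV18}.

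In all these stability results the perturbation is measured through the curvature. A filament can also carry Kelvin waves of short wavelength, small amplitude and slope of order one. Such a perturbation is small only in the uniform norm. It does not leave the tangent close to its original value, and it multiplies the length by a fixed factor. It can also change the motion at leading order: in simulations, Kelvin waves slow down a vortex ring and may even reverse it \cite{BHT}.

The framework for such perturbations is due to Jerrard and Smets \cite{JS}. To a closed rectifiable curve $\zeta$ one attaches the current $[\zeta](X)=\int X(\zeta)\cdot d\zeta$, $X\in C_c^\infty(\R^3,\R^3)$. Smooth solutions satisfy
\begin{equation}\label{weak}
\frac d{dt}[\chi(t)](X)=-\int D(\operatorname{curl}X)(\chi):T\otimes T\,dx .
\end{equation}
Hence a sequence of solutions of bounded length has a subsequence converging to a \emph{generalized flow}, in which $T\otimes T$ is replaced by the second moment of a varifold. The weak-strong uniqueness theorem of \cite{JS} identifies the limit when the initial lengths converge to the length of the limit curve and the evolution of that curve is smooth and embedded. When length is lost the second moment is unknown, and \cite[\S5.2]{JS} contains limits that do not solve \eqref{BF}. Identity \eqref{weak} does not prevent the effect of the oscillations from varying in time, nor the hidden length from coming back at a visible scale.

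We show that neither of these happens. Arbitrary oscillations of bounded length leave a single trace in the limit, namely one real number.

Let $\Gamma_0$ be a closed rectifiable curve of length $L_0$, parametrized by arclength. A sequence $\chi^k$ of smooth closed solutions of \eqref{BF} is called \emph{admissible with ratio $m$} if their lengths $L_k$ tend to $mL_0<\infty$ and if, after orientation preserving reparametrizations, $\chi^k(0,\cdot)\to\Gamma_0$ uniformly. Necessarily $m\geq1$. Nothing is assumed on the curvature of $\chi^k$ or on the structure of the oscillations.

\begin{theorem}\label{main}
Assume that $\Gamma_0$ is locally injective. There is a family $\Gamma(\theta)$, $\theta\in\R$, of closed curves of length $L_0$, defined up to a shift of the arclength parameter, which starts from $\Gamma_0$, solves \eqref{weak}, is the classical solution if $\Gamma_0$ is smooth, and has the following properties.

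\noindent
(i) {\bf\em The limit is a binormal flow with constant speed:} Every admissible sequence has a subsequence for which there is $\nu\in\R$ such that, for all $X$ and locally uniformly in $t\in\R$,
$$[\chi^k(t)](X)\longrightarrow[\Gamma(\nu t)](X).$$
(ii) {\bf\em Bounds on the speed:} If the ratio is $m$, then
$$\frac{3-m^2}{2m}\leq\nu\leq m.$$
(iii) {\bf\em The selfsimilar structure at a corner:} Suppose that $\Gamma_0$ is piecewise $C^2$ and that its one-sided tangents are nowhere opposite. Let $\Theta$ be the profile with $A^\pm=\Gamma_0'(0^\pm)$. Then, for suitable origins of arclength and locally uniformly in $s$,
$$\lim_{\theta\to0^+}\frac{\Gamma(\theta,\sqrt\theta\,s)-\Gamma_0(0)}{\sqrt\theta}=\Theta(s).$$
(iv) {\bf\em The effect of Kelvin waves:} Let $\Gamma_0$ be smooth with $L_0=2\pi$, and let $(e_1,e_2,\Gamma_0')$ be a smooth periodic direct orthonormal frame. For small $\delta>0$ the solutions with initial curves
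\begin{equation}\label{kelvin}
\Gamma_0(s)+\frac\delta N\big(\cos(Ns)\,e_1(s)+\sin(Ns)\,e_2(s)\big),\qquad N\to\infty,
\end{equation}
have ratio $\sqrt{1+\delta^2}$, and (i) holds for them with $|\nu-1+\delta^2|\leq C\delta^3$, where $C$ is absolute.

\noindent
(v) {\bf\em Speeds that occur:} For every $\Gamma_0$ and every $\nu\in(0,1]$, some admissible sequence with ratio $\nu^{-1/2}$ converges to $\Gamma(\nu t)$. If $\Gamma_0$ is a circle, the lower bound in (ii) is attained for every $m$.
\end{theorem}

\begin{remark}
By (i), the orbits of \eqref{BF} are stable under uniform perturbations of bounded length, and only the clock can change. By (v), the clock does change. By (ii), $m=1$ forces $\nu=1$, so the family $\Gamma$ is unique. If $\nu>0$, (i) and (iii) show that a corner under such perturbations still opens as $\sqrt{\nu t}\,\Theta(s/\sqrt{\nu t})$, when the perturbation is sent to zero first and then $t\to0$.
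\end{remark}

\begin{remark}
We do not determine the exact set of attainable pairs $(m,\nu)$. In particular we do not claim that the upper bound in (ii) is sharp. The convergence in (i) is that of currents, so it does not see arcs that are run through once in each direction. The example on the circle in (v) is one of Kida's solutions \cite{Ki}. The use of wrapped helices and of modified speeds in this context goes back to \cite{JS12,JS}, and we include the example for completeness.
\end{remark}

The proof uses the spectral curve of a closed filament, for which see \cite{GS}. The logarithm of the norm of a Floquet solution is the sum of a harmonic function, exactly linear in $t$ and $x$, and of a difference of Green potentials. The harmonic part is the analogue of the real normalized abelian integrals of Whitham theory \cite{Kr}. The key point is that the potentials are bounded in terms of the length and the discriminant alone. A bilinear identity then shows that the harmonic part grows at most quadratically, once a sliding along the curve is removed. On the limiting spectral curve such functions form a space of dimension two. One dimension is the sliding and the other is $\nu$. The dimension count is a three-annulus argument in the manner of \cite{Si,CM}. To return from matrices to curves we use hyperbolic development and trees, an idea of Hambly and Lyons \cite{HL}; see also \cite{Me} for the recovery of length from the signature.

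Section 2 fixes the notation, and Section 3 contains the estimates for smooth solutions. Parts (i) and (ii) are proved in Section 4, part (iii) in Section 5, and parts (iv) and (v) in Section 6. The appendix proves Lemma \ref{tree}.

\section{The monodromy and the spectral curve}
\subsection{The development of a curve}
We write $\lambda=a+iy$ and $\C^+=\{y>0\}$. For $v\in\R^3$ put $\hat v=-\frac i2\,v\cdot\sigma$, with $\sigma$ the Pauli matrices, so that $[\hat v,\hat w]=\widehat{v\wedge w}$. A \emph{loop} is an entire map $A:\C\to SL_2(\C)$ with $A(\R)\subset SU(2)$ and $A(0)=I$. For a loop, $\log\|A\|$ is subharmonic, nonnegative and even in $y$. We define $\Pi(A)\in\R^3$ by $A'(0)=\widehat{\Pi(A)}$. Then $\Pi(AB)=\Pi(A)+\Pi(B)$.

The \emph{development} of a rectifiable curve $\zeta$ is the solution of $d\Phi=\lambda\,d\hat\zeta\,\Phi$, $\Phi(0)=I$. Each $\Phi(x)$ is a loop, and
$$\Pi(\Phi(x))=\zeta(x)-\zeta(0),\qquad \|\Phi(x,\lambda)\|\leq e^{\ell|y|/2},$$
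where $\ell$ is the length of the arc from $0$ to $x$. If curves of bounded length converge uniformly, then their iterated integrals converge. So their developments converge locally uniformly in $\lambda$.

For a closed curve of length $L>0$, the \emph{monodromy} $M$ is the development over one period and the \emph{discriminant} is $D=\frac12\operatorname{tr}M$. Let $\mu^{\pm1}$ be the eigenvalues of $M$ and $\gamma=\log|\mu|$. Then $|\gamma|\leq L|y|/2$. We call the curve \emph{taut} if
\begin{equation}\label{taut}
\kappa^{-1}|\gamma(\kappa\lambda)|\longrightarrow Ly/2\quad\text{in }L^1_{loc}(\C^+)\text{ as }\kappa\to\infty .
\end{equation}

\begin{lemma}\label{tree}
(a) A locally injective closed rectifiable curve is taut.

(b) Let $\zeta$ be taut, with length $L$ and monodromy $M$. Let $\tilde\zeta$ be a closed Lipschitz curve with monodromy $EME^{-1}$, where $E$ is a loop of exponential type, and suppose that $\tilde\zeta(0)=\zeta(0)+\Pi(E)$. Then $[\tilde\zeta]=[\zeta]$. If $\tilde\zeta$ also has length $L$, the two arclength parametrizations differ by a shift.
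\end{lemma}

\subsection{The spectral curve}
For a taut curve $D$ is not constant, so $Z=\{\lambda\in\C^+:D^2=1\}$ is discrete. Let $\pi:\Sigma\to\C^+$ be the two-sheeted Riemann surface of $\mu$. It may be disconnected, and it is ramified at most over $Z$. The exchange of sheets is $P\mapsto P^*$. Even functions on $\Sigma$ are identified with functions of $\lambda$. The function $\gamma$ is harmonic and odd on $\Sigma$. The eigenline of $M$ for $\mu$ is holomorphic in $P\in\Sigma$, and we let $\psi(P)$ be a unit vector in it.

To $\psi\in\C^2\setminus\{0\}$ we attach $n=\psi^*\sigma\psi/|\psi|^2\in\mathbb S^2$. If $\psi_x=\lambda\hat T\psi$ with $|T|=1$, and $c=T\cdot n$, then
\begin{equation}\label{riccati}
\partial_x\log|\psi|=\frac y2\,c,\qquad n_x=a\,T\wedge n+y\,(T-cn).
\end{equation}
In particular, where $|T_x|\leq K$, the angle $\vartheta\in[0,\pi]$ between $n$ and $T$ satisfies
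\begin{equation}\label{angle}
\vartheta_x\leq K-y\sin\vartheta .
\end{equation}
The same inequality holds for the angle between $n$ and $-T$ when $x$ is reversed.

Finally, if $\psi_\pm$ are unit vectors and $d=|\det(\psi_+,\psi_-)|$, then every matrix $A$ satisfies
\begin{equation}\label{norm}
\|A\|\leq\big(|A\psi_+|+|A\psi_-|\big)/d .
\end{equation}

\section{The Floquet solutions of a smooth filament}
Let $\chi$ be a smooth closed solution of length $L$ and let $J=T\wedge T_x$. Since $T_t=J_x$ and $T\wedge J=-T_x$, the system
$$\Psi_x=\lambda\hat T\,\Psi,\qquad\Psi_t=(\lambda\hat J-\lambda^2\hat T)\,\Psi,\qquad\Psi(0,0)=I$$
is compatible. Each $\Psi(t,x)$ is a loop, with $\Pi(\Psi(t,x))=\chi(t,x)-\chi(0,0)$. If $M$ is the monodromy of $\chi(0,\cdot)$, then $\Psi(t,x+L)=\Psi(t,x)M$. So the monodromy of $\chi(t,x+\cdot)$ is
$$M(t,x)=\Psi(t,x)M\Psi(t,x)^{-1}.$$
For $P\in\Sigma$ put $h(t,x,P)=\log|\Psi(t,x)\psi(P)|$, and let $n$ and $c$ correspond to $\Psi(t,x)\psi(P)$. These two are $L$-periodic in $x$, and
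\begin{equation}\label{hder}
h_x=\frac y2\,c,\qquad h_t=\frac y2\,J\cdot n-ay\,c,\qquad h(t,x+L)=h(t,x)+\gamma .
\end{equation}
For $\lambda\notin Z$ let $d(t,x,\lambda)\in(0,1]$ be the modulus of the determinant of the two unit eigenvectors of $M(t,x,\lambda)$.

\subsection{A bound that is uniform in time}
Define
\begin{equation}\label{W}
W(\lambda)=\frac{Ly}2+1-\log|\mu-\mu^{-1}|=\frac{Ly}2+1-\frac12\log|4(D^2-1)| .
\end{equation}

\begin{prop}\label{linear}
There is an odd harmonic function $\Omega$ on $\Sigma$ such that, for all $(t,x)$ and all $P$ over $\lambda\notin Z$,
$$\Big|h(t,x,P)-\frac xL\,\gamma(P)-t\,\Omega(P)\Big|\leq W(\lambda),\qquad-\log d(t,x,\lambda)\leq W(\lambda).$$
\end{prop}

\begin{proof}
\emph{Step 1: the potentials.} If $\psi$ is a local nonvanishing holomorphic section of the eigenline, then $\log|\Psi(t,x)\psi|$ is subharmonic. Its Laplacian is a smooth positive measure $A_{t,x}$ on $\Sigma$ that does not depend on the section, and
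$$\Delta h(t,x,\cdot)=A_{t,x}-A_{0,0}.$$
Let $\rho(\lambda)$ be the average of $\log|\det(v,M(t,x,\lambda)v)|$ over the unit vectors $v\in\C^2$. It is subharmonic and $\rho\leq Ly/2$. If $\psi_\pm$ are eigenvectors of $M(t,x,\lambda)$, then
$$\det(v,M(t,x)v)=\pm(\mu-\mu^{-1})\,\frac{\det(v,\psi_+)\det(v,\psi_-)}{\det(\psi_+,\psi_-)} .$$
The average of $\log|\det(v,\psi)|$ is $\log|\psi|-\frac12$. Taking $\psi_\pm$ holomorphic we get $\Delta\rho=\pi_*A_{t,x}$ off $Z$, hence $\Delta\rho\geq\pi_*A_{t,x}$ on $\C^+$. Taking them of norm one we get
$$0\leq Ly/2-\rho=W+\log d\leq W .$$
This gives the bound on $d$.

Let $g_{t,x}$ be the Green potential of $\pi_*A_{t,x}$ on $\C^+$, and let $\cG_{t,x}$ be that of $A_{t,x}$ on $\Sigma$. By the Riesz decomposition, a nonnegative superharmonic function dominates the Green potential of any measure below its Riesz measure. Applying this to $Ly/2-\rho$ and then to $g_{t,x}\circ\pi$ gives
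$$0\leq\cG_{t,x}\leq g_{t,x}\circ\pi\leq W\circ\pi .$$
Therefore $H(t,x,\cdot)=h(t,x,\cdot)+\cG_{t,x}-\cG_{0,0}$ is harmonic on $\Sigma$, and $|h-H|\leq W$.

\emph{Step 2: large $y$.} In the rest of the proof the constants may depend on $\chi$ and on $(t,x)$. Let $K>0$ bound $|T_x|$ on a time interval containing $0$, $1$ and $t$. For $y\geq4K$, \eqref{angle} shows that the cap $\vartheta\leq\arcsin(2K/y)$ is invariant as $x$ increases. The monodromy has a fixed point in this cap, and for it $\gamma>0$. The opposite cap contains the other eigenline. So, with $\varepsilon=\operatorname{sign}\gamma(P)$, we have $|n-\varepsilon T|\leq C/y$. By \eqref{hder},
$$h_x=\varepsilon y/2+O(1/y),\qquad h_t=-\varepsilon ay+O(1+|a|/y).$$
For $y\leq4K$ we only use $|h_x|+|h_t|\leq Cy(1+|a|)$. Since $\gamma=h(0,L)$, in both ranges
$$\Big|h(t,x,P)-\frac xL\gamma(P)-t\,h(1,0,P)\Big|+|h(1,0,P)+h(1,0,P^*)|\leq Cb,$$
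where $b=\frac y{1+y}+\frac{|a|y}{1+y^2}$.

\emph{Step 3: linearity.} Put $\Omega=H(1,0,\cdot)$. Let $f$ be either $H(t,x,\cdot)-x\gamma/L-t\Omega$ or $\Omega(P)+\Omega(P^*)$. The maximum $f^\sharp(\lambda)$ of $|f|$ on the fibre is continuous and subharmonic on $\C^+$. By Steps 1 and 2, $f^\sharp\leq Cb+g$ with $g$ a Green potential.

The function $b$ is continuous up to $\R$ and vanishes there, and $\int_0^\pi b(Re^{i\varphi})\sin\varphi\,d\varphi$ is bounded in $R$. Compare the subharmonic function $f^\sharp-g$ with the Poisson integral of $Cb$ on the half disc of radius $R$, and let $R\to\infty$. This gives $f^\sharp\leq g$. A subharmonic minorant of a Green potential is nonpositive, so $f=0$.
\end{proof}

\subsection{A bilinear identity}
We write $\langle f\rangle$ for the limit of $t^{-1}\int_0^t\int_0^Lf\,dx\,dt'$ along a sequence of times tending to infinity. The sequence is chosen so that the countably many averages we use exist. Thus
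\begin{equation}\label{means}
\langle1\rangle=L,\qquad\langle c\rangle=2\gamma/y,\qquad\langle|n-T|^2\rangle=2(L-2\gamma/y).
\end{equation}
Quantities attached to a second point $P'$ carry a prime.

\begin{prop}\label{bilinear}
For $P,P'$ over $\C^+\setminus Z$,
\begin{equation}\label{bil}
\Omega\gamma'-\Omega'\gamma=-\frac{yy'}4\Big\langle(a-a')(3cc'-n\cdot n')-(yc+y'c')\,T\cdot(n\wedge n')\Big\rangle .
\end{equation}
In particular, on all of $\Sigma\times\Sigma$,
\begin{equation}\label{bilbound}
|\Omega\gamma'-\Omega'\gamma|\leq L\,yy'\,(|a-a'|+y+y').
\end{equation}
\end{prop}

\begin{proof}
Write $h=x\gamma/L+t\Omega+r$. The function $r$ is periodic in $x$, and $r$ and $r_x$ are bounded uniformly in $t$. We have
$$\int_0^L(h_th'_x-h_xh'_t)\,dx=\Omega\gamma'-\Omega'\gamma+\frac d{dt}\int_0^L\Big(\frac{\gamma'r-\gamma r'}L+r\,r'_x\Big)dx,$$
and the last term has time average zero. On the other hand $J\wedge T=T_x$, so \eqref{hder} gives
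$$h_th'_x-h_xh'_t=\frac{yy'}4\Big(T_x\cdot(n\wedge n')-2(a-a')cc'\Big).$$
We integrate the first term by parts and use that, by \eqref{riccati},
$$T\cdot(n\wedge n')_x=(a-a')(cc'-n\cdot n')-(yc+y'c')\,T\cdot(n\wedge n').$$
This proves \eqref{bil}. The bound \eqref{bilbound} follows, and extends over $Z$ by continuity.
\end{proof}

\section{The limit of an admissible sequence}
From now on $M,D,Z,\Sigma,\gamma$ and $\psi(P)$ belong to $\Gamma_0$, which is taut by Lemma \ref{tree}. The objects that belong to $\chi^k$ carry an index $k$. The odd function $w=2\gamma/(L_0y)$ satisfies $|w|\leq1$, and $|w(\kappa\,\cdot)|\to1$ locally in measure as $\kappa\to\infty$.

\subsection{Harmonic functions of quadratic growth}
Let $\cH$ be the space of odd harmonic functions $\Omega$ on $\Sigma$ such that $|\Omega|\leq Cy(1+|\lambda|)$ for some $C$. It contains $\gamma$. Let $B_R^+=\{\lambda\in\C^+:|\lambda|<R\}$, and let $\cN(\Omega,R)$ be the quadratic mean of $|\Omega|$ on $B_R^+$.

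\begin{lemma}\label{blow}
Let $r_0>0$, $R_j\to\infty$, and $\Omega_j\in\cH$ with $\cN(\Omega_j,r_0R_j)=1$. A subsequence of $f_j=(w\Omega_j)(R_j\,\cdot)$ converges in $L^2(B_r^+)$, for all $r<r_0$, to a harmonic function $f$ that vanishes on the diameter. Moreover $\cN(\Omega_j,rR_j)\to\cN(f,r)$ for $r<r_0$, and $\cN(f,r_0)\leq1$.
\end{lemma}

\begin{proof}
We rescale by $R_j$, keep the name $\Omega_j$, and write $w_j=w(R_j\,\cdot)$ and $\gamma_j=yw_j$. The even functions used below are smooth on the double cover. So the formulas for their Laplacians hold on $\C^+$ in the sense of distributions.

The function $|\Omega_j|$ is subharmonic and vanishes on $\R$, so $|\Omega_j|\leq C_ry$ on $B_r^+$ for $r<r_0$. Since $\Delta\Omega_j^2=2|\nabla\Omega_j|^2$, the sequence $|\nabla\Omega_j|$ is bounded in $L^2_{loc}(B_{r_0}^+)$. Since $\gamma_j$ is harmonic and $\gamma_j^2\to y^2$ in $L^1_{loc}$,
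$$|\nabla w_j|^2=\frac{\Delta\gamma_j^2}{2y^2}-\frac{\partial_y\gamma_j^2}{y^3}+\frac{\gamma_j^2}{y^4}\longrightarrow0$$
in distributions. The left side is nonnegative, so it tends to zero in $L^1_{loc}$. Thus $f_j$ is bounded in $H^1_{loc}$, and
$$\Delta f_j=2\nabla w_j\cdot\nabla\Omega_j-2y^{-1}\Omega_j\,\partial_yw_j\longrightarrow0\quad\text{in }L^1_{loc}.$$
Finally $\Omega_j^2-f_j^2=(1-w_j^2)\Omega_j^2\to0$ in $L^1(B_r^+)$. The lemma follows from Rellich's theorem, the bound $C_ry$ and Fatou's lemma.
\end{proof}

\begin{prop}\label{dim}
The space $\cH$ has dimension at most two.
\end{prop}

\begin{proof}
Put $q=2^{5/2}$. A limit in Lemma \ref{blow} has the form $f=\sum_{l\geq1}c_l\,\Im\lambda^l$, with
$$\cN(f,r)^2=\sum_{l\geq1}\frac{c_l^2\,r^{2l}}{2l+2}.$$
We claim that for all large $R$ and all $\Omega\in\cH\setminus\{0\}$:

(A) if $\cN(\Omega,2R)\geq q\,\cN(\Omega,R)$, then $\cN(\Omega,4R)\geq q\,\cN(\Omega,2R)$;

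(B) if $w\Omega$ is orthogonal to $y$ and $ay$ in $L^2(B_R^+)$, then $\cN(\Omega,2R)\geq q\,\cN(\Omega,R)$.

Suppose that (A) fails along $R_j\to\infty$. Lemma \ref{blow} with $r_0=4$ gives $f$ with
$$\cN(f,2)\geq q\,\cN(f,1),\qquad\cN(f,4)\leq1\leq q\,\cN(f,2).$$
Then $f\ne0$, and there is equality in the Cauchy--Schwarz inequality $\cN(f,2)^2\leq\cN(f,1)\cN(f,4)$. So $f$ is homogeneous, of degree $5/2$, which is impossible.

Suppose that (B) fails. The lemma with $r_0=2$ gives $f$ with $c_1=c_2=0$, $\cN(f,2)\leq1$ and $\cN(f,1)\geq1/q$. This contradicts $\cN(f,2)\geq8\,\cN(f,1)$.

If $\dim\cH\geq3$, fix a large $R$ and choose $\Omega\neq0$ as in (B). By unique continuation $\cN(\Omega,R)>0$, and (A) gives $\cN(\Omega,2^lR)\geq q^l\cN(\Omega,R)$ for all $l$. This is incompatible with quadratic growth.
\end{proof}

\subsection{The speed}
Let $\chi^k$ be admissible with ratio $m$. We choose the origin of arclength at the point corresponding to $\Gamma_0(0)$, so that $M_k\to M$ locally uniformly. Near each $\lambda\notin Z$ the two sheets of $\Sigma_k$ then converge to those of $\Sigma$, and we use the same letter for corresponding points.

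Fix $P_*\in\Sigma$ with $\gamma(P_*)>0$ and remove the sliding by setting
\begin{equation}\label{gauge}
\tilde\Omega_k=\Omega_k-v_k\gamma_k,\qquad v_k=\Omega_k(P_*)/\gamma_k(P_*).
\end{equation}
By \eqref{bilbound}, uniformly in $k$,
\begin{equation}\label{quad}
|\tilde\Omega_k|\leq Cy(1+|\lambda|).
\end{equation}
We pass to a subsequence along which $\tilde\Omega_k$ converges locally uniformly over $\C^+\setminus Z$. The singularities of the limit $\Omega$ are removable, so $\Omega\in\cH$. This is the subsequence in Theorem \ref{main}.

Admissible sequences with $m=1$ exist: round off the corners of slightly perturbed inscribed polygons. We fix one, extracted as above, and call it the \emph{reference sequence}. Its limit function is denoted by $\Omega^1$. If $\Gamma_0$ is smooth we take the constant sequence.

\begin{lemma}\label{speed}
There is a unique $\nu\in\R$ such that $\Omega-\nu\Omega^1\in\R\gamma$, and it satisfies (ii). If, on the sheet $\gamma>0$, $\Omega=-\beta ay+o(|\lambda|^2)$ along the rays of $\C^+$, then $\nu=\beta$.
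\end{lemma}

\begin{proof}
Choose $\kappa_j\to\infty$ and a set $S\subset\C^+$ of full measure such that, for $\lambda\in S$, we have $\kappa_j\lambda\notin Z$ and $|w(\kappa_j\lambda)|\to1$. Given $\lambda,\lambda'\in S$ with $a\neq a'$, let $P,P'$ lie over $\kappa_j\lambda,\kappa_j\lambda'$ on the sheet $\gamma>0$, and put
$$s_j(\Omega)=-\frac{2\big(\Omega(P)\gamma(P')-\Omega(P')\gamma(P)\big)}{L_0\,\kappa_j^3\,yy'(a-a')} .$$
This is linear in $\Omega$ and vanishes on $\gamma$. By \eqref{bil},
\begin{equation}\label{sj}
s_j(\Omega)=\lim_{k\to\infty}\frac1{2L_0}\Big\langle3cc'-n\cdot n'-\frac{yc+y'c'}{a-a'}\,T\cdot(n\wedge n')\Big\rangle_k .
\end{equation}
Below, $o(1)$ refers to $k\to\infty$ followed by $j\to\infty$. By \eqref{means}, $\langle1\rangle_k=mL_0+o(1)$ and $\langle c\rangle_k=L_0+o(1)$.

If $m=1$, then $\langle|n-T|^2+|n'-T|^2\rangle_k=o(1)$. Hence $s_j(\Omega^1)\to1$, and $\Omega^1\notin\R\gamma$. By Proposition \ref{dim}, $\gamma$ and $\Omega^1$ form a basis of $\cH$. This defines $\nu$, and shows that $s_j(\Omega)\to\nu$ for every choice of $\lambda,\lambda'$. The last assertion of the lemma follows from the definition of $s_j$.

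To prove (ii), take $\lambda_1,\dots,\lambda_N\in S$ with imaginary parts in $[1,2]$ and real parts at mutual distances at least $N$. Let $\bar n$ be the mean of the $N$ corresponding vectors $n$, and let $\bar c=T\cdot\bar n$. We average \eqref{sj} over all pairs of distinct points. The triple products and the missing diagonal terms contribute $O(1/N)$, so
$$\tfrac12\big\langle3\bar c^2-|\bar n|^2\big\rangle_k=\nu L_0+O(1/N)+o(1).$$
Since $|\bar c|\leq|\bar n|\leq1$, the left side is at most $\langle1\rangle_k$. By Cauchy--Schwarz it is at least $\frac12\big(3\langle\bar c\rangle_k^2/\langle1\rangle_k-\langle1\rangle_k\big)$. Letting $N\to\infty$ last, we get $\frac12(3/m-m)\leq\nu\leq m$.
\end{proof}

\subsection{Identification of the limit}\label{ident}
Fix $t$, and put $x_k=-tv_kL_k$ and $G_k(x)=\Psi_k(t,x_k+x)$. Proposition \ref{linear} and \eqref{gauge} give
$$\Big|\log|G_k(x)\psi_k(P)|-\frac x{L_k}\gamma_k-t\tilde\Omega_k\Big|\leq W_k .$$
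By \eqref{norm} and the bound on $d$,
\begin{equation}\label{Gbound}
\log\|G_k(x)\|\leq\frac{|x|y}2+|t|\,|\tilde\Omega_k|+2W_k+1 .
\end{equation}
Let $W$ be given by \eqref{W} with $L=mL_0$ and the discriminant of $\Gamma_0$. Since $D_k\to D$ and $D$ is not constant, $W_k\to W$ pointwise off $Z$ and in $L^1(B_R^+)$ for all $R$. By \eqref{quad} and the mean value inequality, the loops $G_k(x)$ are locally bounded on $\C$. In particular $\chi^k(t,x_k)$ is bounded.

Take any further subsequence along which $G_k(x)\to G(x)$ and $\chi^k(t,x_k+x)\to\zeta(x)$ locally uniformly. The curve $\zeta$ is closed and $1$-Lipschitz, with period $mL_0$ and monodromy $G(0)MG(0)^{-1}$. Moreover $G_x=\lambda\hat\zeta_xG$ and $\Pi(G(x))=\zeta(x)-\Gamma_0(0)$. Off $Z$ we have
\begin{equation}\label{Glim}
\Big|\log|G(x)\psi(P)|-\frac{x}{mL_0}\gamma-t\Omega\Big|\leq W,
\end{equation}
and the unit eigenvectors of the monodromy of $\zeta$ satisfy $-\log d\leq W$.

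Do the same for the reference sequence at the time $\theta=\nu t$, and call the limits $\zeta^1$, $G^1$, $W^1$. Note that $W^1\leq W$. The curve $\zeta^1$ has length at most $L_0$ and discriminant $D$. By \eqref{taut} for $\Gamma_0$, it has length exactly $L_0$ and is taut.

The loop $E=G(0)G^1(0)^{-1}$ conjugates the monodromy of $\zeta^1$ to that of $\zeta$, and $\Pi(E)=\zeta(0)-\zeta^1(0)$. Apply \eqref{norm} with the unit vectors in the directions $G^1(0)\psi(P)$ and $G^1(0)\psi(P^*)$. By \eqref{Glim} and Lemma \ref{speed},
$$\log\|E\|\leq|t|\,|\Omega-\nu\Omega^1|+3W+1\leq Cy+3W+1 .$$
As $D$ has exponential type, Jensen's formula shows that the mean of $W$ on $B_R^+$ is $O(R)$ for large $R$. So $E$ has exponential type, and Lemma \ref{tree} gives $[\zeta]=[\zeta^1]$.

We first apply this to two subsequences of the reference sequence. By the last part of Lemma \ref{tree}, $\zeta^1$ does not depend on the subsequence, up to a shift. We call this curve $\Gamma(\theta)$. For a general admissible sequence, every subsequential limit of $[\chi^k(t)]$ is then $[\Gamma(\nu t)]$, which proves the convergence in (i) for each $t$. It is locally uniform because, by \eqref{weak}, the functions $t\mapsto[\chi^k(t)](X)$ are uniformly Lipschitz.

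Along the reference sequence no length is lost at any time. So the tangent vectors converge strongly in $L^2$, after shifts, and \eqref{weak} passes to the limit by dominated convergence. This completes the construction of $\Gamma$ and the proof of (i) and (ii).

\section{The selfsimilar structure at a corner}
The next lemma is also used in Section 6.

\begin{lemma}\label{poisson}
Let $Y\geq2$ and $16Y\leq R\leq\infty$. Let $u$ be harmonic near $\{y\geq Y,\ |\lambda|\leq R\}$, with $|u|\leq C_0y|\lambda|$ on this set. Then there is $\beta=O(1)$ such that
$$u=-\beta ay+O\big(|\lambda|\log|\lambda|+|\lambda|^3/R\big)\qquad\text{for }y\geq Y,\ |\lambda|\leq R/8,$$
with constants depending only on $C_0$ and $Y$.
\end{lemma}

\begin{proof}
It suffices to treat finite $R$. Put $y_1=y-Y$. Let $u_1$ be the Poisson integral in $\{y>Y\}$ of the boundary values $u(s+iY)1_{|s|\leq R/2}$, which are $O(1+|s|)$. For $|s|>2|\lambda|$ the Poisson kernel is $y_1/(\pi s^2)+O(|\lambda|^2|s|^{-3})$. Hence $u_1=\alpha_1y_1+O(|\lambda|\log|\lambda|)$ for some number $\alpha_1$.

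The function $u-u_1$ is $O(R^2)$ on the half disc of centre $iY$ and radius $R/2$, and it vanishes on the diameter. By reflection it equals $\alpha_2y_1-\beta ay_1+O(|\lambda|^3/R)$ with $\beta=O(1)$. Evaluating at $2iY$ gives $\alpha_1+\alpha_2=O(1)$.
\end{proof}

\begin{proof}[Proof of (iii)]
\emph{Step 1: the spectral data.} There is $\eta>0$ such that the tangent of $\Gamma_0$ turns by at most $\pi-2\eta$ at each corner. If $\vartheta\leq\eta$ just before a corner, then $\vartheta\leq\pi-\eta$ just after it. For large $y$, \eqref{angle} then gives $\vartheta\leq Ce^{-ys/C}+C/y$ at distance $s$ along the next smooth arc. So the monodromy maps the cap $\vartheta\leq\eta$ at $s=0^-$ into itself, and its fixed point satisfies $\int(1-c)\,ds=O(1/y)$. The other eigenline is treated by reversing $s$.

Therefore there is $Y\geq2$ such that $|\gamma|=L_0y/2+O(1)\geq1$ for $y\geq Y$. As $y\to\infty$, the eigenlines with $\gamma>0$ and $\gamma<0$ tend to the lines of two unit vectors $\psi_+$ and $\psi_-$, with $n=A^-$ and $n=-A^+$ respectively. These vectors are independent.

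It follows that $W^1=O(1)$ for $y\geq Y$. On horizontal strips $\log|D^2-1|$ is subharmonic and bounded above, and it is bounded below on $y=Y$. So $W^1$ has bounded integrals on the rectangles $[a,a+1]\times[0,Y]$. Finally, by Lemmas \ref{poisson} and \ref{speed},
$$\Omega^1=-ay+O(|\lambda|\log|\lambda|)\qquad\text{for }y\geq Y,\ \gamma>0 .$$

\emph{Step 2: rescaling.} Let $G_\theta(x,\lambda)$ be the loops of \S\ref{ident} for the reference sequence at time $\theta>0$. By \eqref{quad}, \eqref{Gbound} and Step 1, the loops $G_\theta(\sqrt\theta\,x,\lambda/\sqrt\theta)$ are locally bounded as $\theta\to0$. Let $G(x,\lambda)$ be a subsequential limit. Then $\zeta=\Pi(G)$ is the corresponding limit of the rescaled curves. It is $1$-Lipschitz and $G_x=\lambda\hat\zeta_xG$. By \eqref{Glim},
\begin{equation}\label{corner}
\Big|\log|G(x,\lambda)\psi_\pm|\mp\Big(\frac x2-a\Big)y\Big|\leq C\qquad(x\in\R,\ y>0).
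\end{equation}
Suppose that two entire $SL_2(\C)$-valued functions $G_1,G_2$, unitary on $\R$, satisfy \eqref{corner} for the same $x$. The determinant of $G_1\psi_+$ and $G_1\psi_-$ is a nonzero constant, and the product of their norms is bounded. So $G_2G_1^{-1}$ is bounded by \eqref{norm}, and is therefore constant. In particular $G$ does not depend on the subsequence.

\emph{Step 3: the profile equation.} For real $r$, the function $G(x+2r,\lambda+r)$ also satisfies \eqref{corner}. Hence
$$G(x+2r,\lambda+r)=G(x+2r,r)\,G(x,\lambda).$$
Differentiating at $r=0$ gives $G_\lambda=(\hat\zeta-2\lambda\hat\zeta_x)G$ for almost every $x$. This shows that $\zeta_x$ is locally Lipschitz. Compatibility with the equation for $G_x$ then reads
$$\zeta_{xx}=\tfrac12\,\zeta\wedge\zeta_x,$$
so $|\zeta_x|$ is constant.

As $x\to\pm\infty$, every limit of $G(x,\lambda/|x|)$ satisfies \eqref{corner} with $\frac x2-a$ replaced by $\pm\frac12$. So does $\exp(\pm\lambda\hat A^\pm)$, and the argument of Step 2 shows that the two coincide. Thus $\zeta(x)/x\to A^\pm$, and consequently $|\zeta_x|=1$. Now $(\zeta\cdot\zeta_x)_x=1$, so after a shift $\zeta\cdot\zeta_x=x$. This gives $\zeta_x\wedge\zeta_{xx}=\frac12(\zeta-x\zeta_x)$, which is \eqref{profile}. Hence $\zeta=\Theta$.
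\end{proof}

\section{Kelvin waves and the values of the speed}
\subsection{Waves of small slope}
We prove (iv). The sequence is indexed by $N$, and we pass to subsequences freely. The derivative of \eqref{kelvin} is $\Gamma_0'+\delta f_2+O(1/N)$, where $(f_1,f_2)$ is $(e_1,e_2)$ rotated by the angle $Ns$. So $m=\sqrt{1+\delta^2}$.

\emph{Step 1: the spectrum.} Put $\lambda=Nz$, and let $E_1,E_2,E_3$ be the standard basis. In an $SU(2)$ lift of the frame $(f_1,f_2,\Gamma_0')$, which is periodic up to sign, the equation of the development becomes
$$\phi_s=\Big(N\big((z-1)\hat E_3+\delta z\hat E_2\big)+O(1+|z|)\Big)\phi .$$
The constant matrix has eigenvalues $\pm\frac i2Nm\,p(z)$, where
$$p(z)=\sqrt{(z-z_0)^2+\delta^2z_0^2},\qquad z_0=m^{-2}.$$
We take the branch with $p\sim z$ at infinity. It is holomorphic off the segment $I=[z_0-i\delta z_0,z_0+i\delta z_0]$, and
\begin{equation}\label{pder}
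p'(0)=1/m,\qquad p''(0)=-\delta^2/m .
\end{equation}
Let $g=\Im p$. On a compact subset of $\C\setminus I$, $g$ is comparable to $\Im z$, and the constant matrix is diagonalized by matrices that are bounded together with their inverses. In these coordinates the cone where the growing component dominates is invariant as soon as $y\geq Y$, with $Y$ depending on the compact set but not on $N$. For such $\lambda$,
\begin{equation}\label{gammaN}
|\gamma_N|=\pi Nm\,g(z)+O(1)\geq1 .
\end{equation}
There we use the sheet $\gamma_N>0$ and regard $\tilde\Omega_N$ as a harmonic function of $\lambda$.

\emph{Step 2: matching the two scales.} By \eqref{quad}, $N^{-2}\tilde\Omega_N(Nz)$ converges to a harmonic function $\omega$ on $\C^+\setminus I$, with $|\omega|\leq C|z|\,\Im z$. We extend it to $\C\setminus I$ by odd reflection. Apply Lemma \ref{poisson} to $\tilde\Omega_N$ with $R=N/2$, and let $\beta$ be a limit of the resulting coefficients. Letting $N\to\infty$ with $\lambda$ fixed, Lemma \ref{speed} gives $\beta=\nu$. Letting $N\to\infty$ with $z$ fixed gives
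\begin{equation}\label{atzero}
\omega=-\frac\nu2\,\Im z^2+O(|z|^3)\qquad(z\to0).
\end{equation}

\emph{Step 3: the value of $\nu$.} For $z\to\infty$ along a ray of $\C^+$ we have $g/\Im z\to1$. By \eqref{means} and \eqref{gammaN}, $\lim_N\langle|n-T|^2\rangle_N$ then tends to zero. So \eqref{bil} gives
$$\omega(z)g(z')-\omega(z')g(z)=-\Im z\,\Im z'\,\Re(z-z')\,(1+o(1))$$
when two points with different real parts are dilated to infinity. Hence the quadratic part of $\omega$ at infinity is $-\frac12\Im z^2$.

Put $\xi=z-z_0$, $z'=z_0+2i\delta$ and $v=\omega(z')/g(z')$. We have $g(z')\geq\delta$. So the limit of \eqref{bilbound} gives $|\omega-vg|\leq C\delta^2$ on the annulus $2\delta\leq|\xi|\leq4\delta$, with $C$ absolute. The Laurent expansion in $|\xi|>\delta$ is therefore
$$\omega=vg+\Im\Big(-\frac{\xi^2}2+b_1\xi+\sum_{l\geq1}b_{-l}\,\xi^{-l}\Big),\qquad|b_1|\leq C\delta,\quad|b_{-l}|\leq C\delta^2(4\delta)^l,$$
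with real coefficients. At $z=0$ the last sum and its first two derivatives are $O(\delta^3)$. We compare with \eqref{atzero}, using \eqref{pder}. The linear term gives $v=-1+O(\delta)$. The quadratic term gives
$$\nu=1-v\,p''(0)+O(\delta^3)=1-\delta^2+O(\delta^3),$$
which is (iv).

\subsection{Superposition of scales}
Fix $\Gamma_0$. Let $\mathcal A$ be the set of pairs $(m,\nu)$ for which some admissible sequence with ratio $m$ converges to $\Gamma(\nu t)$ as in (i). It contains $(1,1)$. It is closed, by a diagonal argument with a countable dense set of test fields.

Let $\chi^k$ realize $(m,\nu)$, and apply (iv) and a dilation to each smooth curve $\chi^k(0,\cdot)$. We obtain sequences converging to $\chi^k(\nu_kt)$, with $|\nu_k-1+\delta^2|\leq C\delta^3$. A diagonal sequence gives
$$\big(m\sqrt{1+\delta^2},\ \nu\,(1-\delta^2+O(\delta^3))\big)\in\mathcal A .$$
Start from $(1,1)$, repeat this $\lfloor2\delta^{-2}\log m\rfloor$ times, and let $\delta\to0$. We get $(m,m^{-2})\in\mathcal A$ for every $m\geq1$, which is the first part of (v).

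\subsection{Helices wrapped around a circle}
Let $F(\zeta)=B\,E_3\wedge\zeta+VE_3$, and let $\zeta$ be a unit speed solution of $\zeta_{xx}=F(\zeta)\wedge\zeta_x$. Then $F\cdot\zeta_x$ is a constant $c_0$, and $\zeta_x\wedge\zeta_{xx}=F-c_0\zeta_x$. So the image of $\zeta(x-c_0t)$ under the flow of $F$ solves \eqref{BF}. This is a screw motion with vertical speed $V$.

Fix $m>1$ and $c=1/m$, and use cylindrical coordinates $(r,\varphi,\zeta_3)$. Start at $r=1$, $\zeta_3=0$, with a horizontal tangent and $\varphi_x=c$. Writing $r^2=1+2\xi/B$, the equation gives
$$\partial_x\zeta_3=-\xi,\qquad r^2\varphi_x=c+V\xi/B,$$
and, in the variable $s=Bx$,
$$\xi_{ss}=-\Big(1+\frac{V^2}{B^2}\Big)\xi+\frac{1-3\xi^2-cV}B,\qquad\xi(0)=0,\quad\xi_s(0)^2=1-c^2 .$$
For large $B$ and bounded $V$, the solution $\xi$ is periodic and depends smoothly on $(V,1/B)$. Its period is $2\pi+O(1/B)$, and the mean of $\xi^2$ is $\frac12(1-c^2)+O(1/B)$.

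The mean of $\xi$ vanishes exactly when $cV$ equals the mean of $1-3\xi^2$. By the implicit function theorem this holds for a continuous function $V(B)$, with
$$V(B)\longrightarrow\frac{3c^2-1}{2c}=\frac{3-m^2}{2m}.$$
Then $\zeta_3$ is periodic. In each period $\varphi$ increases by $2\pi cB^{-1}(1+o(1))$, and for every large integer $N$ we can choose $B$ so that this equals $2\pi/N$. The resulting curves are closed and converge uniformly to the unit circle, and their lengths tend to $2\pi m$. The unit circle moves vertically with speed one, so $\nu=(3-m^2)/(2m)$. This completes the proof of Theorem \ref{main}, given Lemma \ref{tree}.

\section{Appendix: the tree of loops}
We prove Lemma \ref{tree}. Let $\mathfrak G$ be the group of loops of exponential type. By the Phragm\'en--Lindel\"of principle, each $A\in\mathfrak G$ has a least $|A|\geq0$ such that $\|A(\lambda)\|\leq e^{|A||y|/2}$. By \cite[Theorem 16.1.8]{Ho}, applied to the subharmonic function $\log\|A\|$,
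\begin{equation}\label{type}
\kappa^{-1}\log\|A(\kappa\lambda)\|\longrightarrow|A|\,y/2\quad\text{in }L^1_{loc}(\C^+).
\end{equation}
By Liouville's theorem $|AB^{-1}|$ is a distance on $\mathfrak G$, and it is right invariant. Since $\|A(iy)\|=1+y|\Pi(A)|/2+O(y^2)$, the map $\Pi$ is $1$-Lipschitz.

For matrices $A,B\in SL_2(\C)$, the number $2\log\|AB^{-1}\|$ is the distance between $A^{-1}o$ and $B^{-1}o$ in the hyperbolic space $SL_2(\C)/SU(2)$ with origin $o$. It satisfies Gromov's four point condition with an absolute additive constant. We evaluate four loops at $\kappa\lambda$, divide by $\kappa y$ and use \eqref{type}. This shows that $\mathfrak G$ satisfies the condition with constant zero. Hence $\mathfrak G$ embeds isometrically in a real tree \cite[Chapter 2]{Ch}.

Let $\zeta$ be a closed curve of length $L$, parametrized by arclength on $\R$. Its development $\Phi$ is a $1$-Lipschitz path in this tree, with $\Phi(x+L)=\Phi(x)M$.

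\begin{proof}[Proof of (a)]
Since $\Pi\circ\Phi=\zeta-\zeta(0)$, the path $\Phi$ is locally injective. In a real tree such a path is injective, and distances are additive along it. As $\Pi$ is $1$-Lipschitz, the distance between $\Phi(x)$ and $\Phi(x')$ is at least the length of any polygon inscribed in the corresponding arc of $\zeta$. So it equals $|x-x'|$. In particular $|M|=L$ and $|M^2|=2L$.

By $M^2+I=2DM$ and \eqref{type}, $\kappa^{-1}\log|D(\kappa\lambda)|\to Ly/2$ locally in measure. Since $\log|D|\leq|\gamma|\leq Ly/2$, we obtain \eqref{taut}.
\end{proof}

\begin{proof}[Proof of (b)]
Each $\Phi(x+L)\Phi(x)^{-1}$ has spectral radius $e^{|\gamma|}$. By \eqref{taut}, $\Phi(x)$ and $\Phi(x+L)$ are at distance $L$. So $\Phi$ is a local isometry, and therefore parametrizes a geodesic line $\Lambda$ of the tree.

Let $\tilde\Phi$ be the development of $\tilde\zeta$, let $\tilde L$ be its period, and put $\Xi=\tilde\Phi E$. Then
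$$\Xi(x+\tilde L)=\Xi(x)M,\qquad\tilde\zeta=\zeta(0)+\Pi\circ\Xi .$$
Let $\Phi(f(x))$ be the point of $\Lambda$ nearest to $\Xi(x)$. Right multiplication by $M$ is an isometry that translates $\Lambda$, so $f(x+\tilde L)=f(x)+L$. The function $f$ is locally constant where $\Xi\notin\Lambda$. Hence $\Xi$ meets $\Lambda$, and the union $\mathcal T$ of the two paths is a subtree contained in $\mathfrak G$ and invariant under $M$.

Fix a test field $X$ and $Q_0\in\mathcal T$. For $Q\in\mathcal T$ let $F(Q)$ be the integral of $X$ along the image of the segment $[Q_0,Q]$ under $\zeta(0)+\Pi$. In a tree, $F(Q')-F(Q)$ is the integral along the image of $[Q,Q']$. Thus
$$F(Q')-F(Q)=X\big(\zeta(0)+\Pi(Q)\big)\cdot\big(\Pi(Q')-\Pi(Q)\big)+O\big(|Q'Q^{-1}|^2\big).$$
Summing over fine partitions gives $[\tilde\zeta](X)=F(EM)-F(E)$ and $[\zeta](X)=F(M)-F(I)$. Since $\Pi(M)=0$, the segments $[I,E]$ and $[M,EM]$ have the same image under $\Pi$. So $F(E)-F(I)=F(EM)-F(M)$, and the two currents agree.

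If $\tilde\zeta$ has length $L$, parametrize it by arclength. Then $f$ is $1$-Lipschitz and $f(x+L)=f(x)+L$, so $f$ is a translation. It is nowhere locally constant, so $\Xi=\Phi\circ f$ and $\tilde\zeta=\zeta\circ f$.
\end{proof}

\end{document}
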